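\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[ruled]{algorithm2e}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\operatorname{KL}}

\title{Optimal fill for high-accuracy Cholesky factorization of elliptic problems on grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exact Cholesky factorization of an elliptic problem on a three-dimensional grid with $N$ points requires order $N^{4/3}$ nonzeros and $N^2$ operations, even in the best ordering. We determine how much can be saved by allowing an error $\eps$. For arbitrary uniformly elliptic coefficients, in every dimension $d\ge3$, and for all $\eps$ below a fixed negative power of $N$, we find the minimum fill and operation count over all orderings and all triangular factors, up to constants. In three dimensions the minimum fill is of order $N\min\{N^{1/3},\log^2(1/\eps)\}$. At polynomially small error, near-linear fill is possible exactly when $d\le4$, and near-linear work exactly when $d=3$. The optimum is attained by incomplete Cholesky factorization with a drop tolerance, in an ordering that replaces large separators by sparse lattices of points. We also obtain the size of the smallest Bayesian network that accurately approximates a lattice Gaussian free field.
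\end{abstract}

{\small\noindent\textbf{Keywords:} Gaussian Markov random field; incomplete factorization; lower bound; nested dissection; Poincar\'e inequality; screening effect}

\section{Introduction}

\paragraph{Motivation}
A sparse factorization $A\approx LL^\top$, with $L$ triangular, is a basic tool for discretized elliptic equations and Gaussian Markov random fields. It yields linear solves, a log-determinant and random samples at a cost proportional to the number of nonzeros of $L$, called the fill. The fill depends strongly on the order in which the unknowns are eliminated.

\paragraph{Exact elimination}
On a $d$-dimensional grid of side $n$, with $N=n^d$ points and $d\ge3$, nested dissection has fill of order $n^{2d-2}$ and takes order $n^{3d-3}$ operations \citep{George1973,Lipton1979}. No ordering does better, as \citet{Hoffman1973} showed for the corresponding planar bounds and \citet{Eisenstat1976} showed in three dimensions. These lower bounds are combinatorial. They count a nonzero entry however small it is.

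\paragraph{Approximate elimination}
Discarding small entries has been standard practice for decades \citep{Meijerink1977,Munksgaard1980,Benzi2002}. This raises the question of how sparse a triangular factor can be if we only require $\|A-LL^\top\|\le\eps$. We are interested in errors such as $\eps=N^{-10}$, for which the factor can stand in for the exact one. In this regime, for $d\ge3$, we know of no earlier upper bound of smaller order than exact nested dissection, and of no superlinear lower bound.

\paragraph{Optimal fill and work}
We answer the question up to constant factors. In three dimensions and at polynomially small error, the optimal fill is of order $N\log^2N$ and the optimal operation count is of order $N\log^7N$. For $d\ge5$ the optimal fill is of order $n^{2d-4}\log^4n$. The upper bounds are attained by a deterministic textbook algorithm in a new ordering. The lower bounds hold for every ordering and every triangular factor, however it is computed, and for every admissible coefficient field, including the constant one.

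\paragraph{Screening in place of separation}
Cutting a cube of side $t$ in two takes about $t^{d-1}$ vertices. We show that reducing the interaction across it to $\eps$ takes only about $t^{d-2}\log^2(1/\eps)$ vertices, if they are spread through the volume. Each such vertex acts as a small absorbing hole, an effect familiar from homogenization \citep{Rauch1975,Cioranescu1982}. Our ordering uses separators for small cubes and scattered vertices for large ones. For the converse, we show that no ordering can pass from a screened cube to an unscreened one without coupling this many vertices to each other.

\paragraph{Related multilevel factorizations}
Incomplete factorizations in fine-to-coarse orderings have long been used as preconditioners \citep[e.g.,][]{Brand1992,Ploeg1996,Chen2021}. The closest rigorous work is that of \citet{Schafer2021}, who deduce exponential decay of Cholesky factors from Poincar\'e-type inequalities and obtain an elliptic solver using $O(N\log^d(N/\eps))$ space. For point values, their theory requires an operator of order greater than $d$. Second-order problems are first transformed to a multiresolution basis. We use the same route from a Poincar\'e inequality to decay, but keep the original unknowns. The decay length is then much larger than the distance between the remaining points, and this is what makes the dimensions three and four critical.

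\paragraph{Randomized and low-rank methods}
Randomized elimination gives relative error $\eta$ with $O(\eta^{-2}N\log^3N)$ nonzeros on any bounded-degree graph \citep{Kyng2016}, and at constant error there are factors with $O(N)$ nonzeros \citep{KLPSS2016}. A cost polynomial in $1/\eta$ gives no gain at the accuracies studied here. Fast direct solvers reach near-linear cost by storing dense blocks in low-rank form \citep[e.g.,][]{Bebendorf2007,Cambier2020,Martinsson2025}. Our results show that in three dimensions neither low-rank compression nor a change of basis is needed for near-linear cost, while for $d\ge5$ entrywise sparsity cannot achieve it.

\paragraph{Outline}
Section~\ref{sec:factors} states the main result and reduces it to a question about exact Schur complements. Section~\ref{sec:upper} constructs the ordering, and Section~\ref{sec:lower} gives the lower bound. Section~\ref{sec:gauss} treats Gaussian fields, and Section~\ref{sec:concl} concludes. The proofs are collected in Appendix~\ref{app:proofs}.

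\section{Approximate Cholesky factors\label{sec:factors}}

\subsection{Setting}

Fix $d\ge3$ and $\Lambda\ge1$. Let $V=\{1,\dots,n\}^d$ with $n\ge6$, and let $N=n^d$. We write $x\sim y$ for nearest neighbors in $\Z^d$ and $|x-y|$ for the maximum-norm distance. Each edge carries an arbitrary conductance $c_{xy}=c_{yx}\in[1,\Lambda]$. Extending functions on $V$ by zero, define the $V\times V$ matrix $A$ by
\[
(Af)(x)=\sum_{y\sim x}c_{xy}\big(f(x)-f(y)\big),\qquad x\in V .
\]
This is the usual discretization of a diffusion operator with Dirichlet boundary conditions. Its quadratic form is $\sum_ec_e(\nabla_ef)^2$, where $\nabla_ef$ is the difference of $f$ along the edge $e$. The Cauchy--Schwarz inequality along coordinate lines gives the lower bound in
\begin{equation}\label{eq:spec}
n^{-2}I\preceq A\preceq4d\Lambda I .
\end{equation}
Throughout, $c$ and $C$ are positive constants that depend only on $d$ and $\Lambda$, and $\asymp$ means equality up to such constants.

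An \emph{$\eps$-factor} consists of an ordering $\prec$ of $V$ and a matrix $L$, with $L_{uv}=0$ for $u\prec v$, such that $\|A-LL^\top\|\le\eps$ in spectral norm. Let $\nu_v$ be the number of nonzeros in column $v$ of $L$, and set
\[
F_p(L)=\sum_{v\in V}\nu_v^{\,p},\qquad p=1,2 .
\]
Thus $F_1$ is the fill, and $F_2$ is the standard operation count for elimination, which we call the work. We assume
\begin{equation}\label{eq:regime}
\ell:=\log(1/\eps)\ge C_0\log n
\end{equation}
for a sufficiently large constant $C_0=C_0(d,\Lambda)$. There is no upper restriction on $\ell$.

\subsection{The optimal fill and work}

The role of the separator size at scale $t\ge1$ is played by
\[
s(t)=t^{d-2}\min\{t,\ell^2\}.
\]
For dyadic $t$, meaning $t\in\{1,2,4,\dots\}$, the grid contains about $Nt^{-d}$ cubes of side $t$. Charging each of them for a dense block of size $s(t)$ gives
\[
\Phi_p=N\sum_{t\le n\text{ dyadic}}t^{-d}s(t)^{p+1}.
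\]

\begin{proposition}[Main result]\label{prop:main}
For every choice of conductances in $[1,\Lambda]$ and every $\eps$ satisfying \eqref{eq:regime}, the minima over all $\eps$-factors satisfy
\[
\min F_1\asymp\Phi_1,\qquad \min F_2\asymp\Phi_2,\qquad \min\max_v\nu_v\asymp s(n).
\]
A single $\eps$-factor attains all three orders. It is computed by Algorithm~\ref{alg:ic} in $O(\Phi_2)$ arithmetic operations, in an ordering that depends only on $d$, $n$ and $\eps$.
\end{proposition}

With $m=\min\{n,\ell^2\}$, summing the geometric series gives the following orders.
\begin{center}
\begin{tabular}{lll}
\hline
dimension & minimum fill & minimum work\\
\hline
$d=3$ & $Nm$ & $Nm^3\log(2n/m)$\\
$d=4$ & $Nm^2\log(2n/m)$ & $n^6m^3$\\
$d\ge5$ & $n^{2d-4}m^2$ & $n^{3d-6}m^3$\\
\hline
\end{tabular}
\end{center}
For $m=n$ these are the classical bounds for exact elimination. Hence exact nested dissection is of optimal order precisely when $\log(1/\eps)$ is at least of order $\sqrt n$.

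\subsection{Reduction to exact Schur complements}

For $D\subset V$ and $R=V\setminus D$, eliminating $D$ leaves the positive definite matrix
\[
S^D=A_{RR}-A_{RD}A_{DD}^{-1}A_{DR}.
\]
Eliminating one more vertex $v$ gives
\begin{equation}\label{eq:step}
S^{D\cup\{v\}}_{xy}=S^D_{xy}-S^D_{xv}S^D_{vy}/S^D_{vv}.
\end{equation}
By induction, the off-diagonal entries of $S^D$ are nonpositive and their absolute values are nondecreasing in $D$. The diagonal entries lie in $(0,2d\Lambda]$. For a given ordering, write $D(v)=\{u:u\prec v\}$.

\begin{algorithm}[t]
\caption{Incomplete Cholesky factorization with drop tolerance $\eps/N$}\label{alg:ic}
Set $\widetilde S=A$ and $L=0$\;
\For{$v\in V$ in increasing order}{
For each $u\succ v$ with $|\widetilde S_{uv}|\le\eps/N$, set $\widetilde S_{uv}=\widetilde S_{vu}=0$\;
For each $u\succeq v$, set $L_{uv}=\widetilde S_{uv}/\widetilde S_{vv}^{1/2}$\;
For all $x,y\succ v$ with $L_{xv}L_{yv}\ne0$, subtract $L_{xv}L_{yv}$ from $\widetilde S_{xy}$\;
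}
\end{algorithm}

The next two lemmas show that, for a fixed ordering, the best sparsity pattern is essentially the set of large entries of the exact Schur complements. The first is the comparison principle of \citet{Meijerink1977}.

\begin{lemma}\label{lem:ic}
In any ordering, Algorithm~\ref{alg:ic} has positive pivots and returns an $\eps$-factor in $O(F_2(L))$ arithmetic operations. If $u\succ v$ and $L_{uv}\ne0$, then $|S^{D(v)}_{uv}|>\eps/N$.
\end{lemma}

\begin{lemma}\label{lem:rigid}
Every $\eps$-factor $L$ has a nonzero diagonal. If $u\succ v$ and $|S^D_{uv}|>4d\Lambda n^2\eps$ for some $D\subset D(v)$, then $L_{uv}\ne0$.
\end{lemma}

\section{An optimal ordering\label{sec:upper}}

\subsection{Screening by a sparse lattice}

For dyadic $\sigma$, let $P_\sigma=V\cap(\sigma\Z)^d$. Removing these points does not disconnect the grid when $\sigma>1$. Nevertheless, as long as they have not been eliminated, they limit the range of the interactions that elimination creates.

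\begin{lemma}\label{lem:screen}
Suppose that $D\cap P_\sigma=\emptyset$. If $u,v\in V\setminus D$ and $|S^D_{uv}|>\eps/N$, then $|u-v|\le C\sigma^{d/2}\ell$.
\end{lemma}

At spacing $\sigma$, a column therefore reaches at most of order $(\sigma^{d/2-1}\ell)^d$ lattice points. This number grows with $\sigma$, but the number of columns decreases as $\sigma^{-d}$. The product is proportional to $\sigma^{d(d-4)/2}$, which explains the transition at $d=4$.

\subsection{Combining walls and points}

At small scales, exact separators are cheaper than screening. For dyadic $t$, let $W_t$ be the set of $v\in V$ having at least one coordinate divisible by $t$. These walls cut the grid into cubes of side less than $t$. Choose the dyadic number $a$ with $a^d\le m<(2a)^d$, and put $b=a^d$. Consider the nested sets
\begin{equation}\label{eq:chain}
V=W_1\cup P_a\supset W_2\cup P_a\supset\dots\supset W_b\cup P_a\supset P_a\supset P_{2a}\supset P_{4a}\supset\dots\supset\emptyset .
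\end{equation}
We eliminate the successive differences from left to right, in any order within each difference. The first phase is nested dissection up to scale $b$, except that the lattice $P_a$ is held back. That lattice then provides the screening while the last walls are eliminated.

\begin{proposition}\label{prop:upper}
In the ordering \eqref{eq:chain}, Algorithm~\ref{alg:ic} returns an $\eps$-factor with $F_1\le C\Phi_1$, $F_2\le C\Phi_2$ and $\max_v\nu_v\le Cs(n)$.
\end{proposition}

Omitting the walls gives an ordering that does not depend on $\eps$. In three dimensions, this costs at most one logarithmic factor when $\eps$ is a fixed power of $1/N$.

\begin{corollary}\label{cor:plain}
Let $d=3$, and eliminate $P_1\setminus P_2$, then $P_2\setminus P_4$, and so on. Algorithm~\ref{alg:ic} returns an $\eps$-factor with $F_1\le CN\ell^3$ and $F_2\le CN\ell^6\log n$.
\end{corollary}

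\section{Lower bounds for all orderings\label{sec:lower}}

\subsection{Hitting probabilities}

For a lattice cube $T$ of side $\tau$, let $3T$ denote the concentric cube of side $3\tau$. Fix a cube $Q_0$ of dyadic side $t\ge2$ such that $Q:=3Q_0\subset V$. Its \emph{dyadic subcubes} are $Q_0$ and the cubes obtained from it by repeated halving.

Consider the random walk that steps from $y$ to $z\sim y$ with probability proportional to $c_{yz}$. For $x\in D\subset Q$, let $h_x(y)=h_x^D(y)$ be the probability that the walk from $y$ reaches $x$ before leaving $D$. Thus $h_x(x)=1$, and $h_x=0$ outside $D$. The uneliminated vertices that are visible from $x$ at level $\delta>0$ are
\[
K(x,\delta)=\{u\in Q\setminus D:\ h_x(y)\ge\delta\text{ for some }y\sim u\}.
\]
Vertices visible from a common point are coupled to each other.

\begin{lemma}\label{lem:visible}
If $u,v\in K(x,\delta)$ are distinct, then $|S^D_{uv}|\ge\delta^2/(2d\Lambda)$.
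\end{lemma}

The next lemma is a converse to Lemma~\ref{lem:screen}: a small set of visible vertices cannot screen, however it is arranged. Vertices that are not visible may be arbitrarily numerous. The proof uses the logarithmic test function of \citet{Moser1961} and an average over lattice paths.

\begin{lemma}\label{lem:prop}
There are constants $c_1,C_1$ with the following property. Let $x\in D\cap Q_0$, $\delta\in(0,1)$, and $K(x,\delta/N)\subset K\subset Q\setminus D$. Suppose that $0\le M\le c_1/t$, and that $|K\cap3T|\le M|T|$ for every dyadic subcube $T$ containing $x$. Then, for at least three quarters of the points $y\in Q_0$,
\[
h_x(y)+\delta\ge\exp\big(-C_1(\log t+t\sqrt M)\big).
\]
\end{lemma}

\subsection{Unavoidable dense blocks}

The classical lower bounds follow the connected components of the eliminated set as they merge \citep{Hoffman1973,Lipton1979}. We follow the superlevel sets of $h_x$ instead. Unlike connectivity, the relation $h_x(y)\ge\delta$ is not transitive, and some of the threshold is lost at each elimination step. Lemma~\ref{lem:prop} recovers this loss unless many vertices are visible.

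\begin{proposition}\label{prop:block}
There is a constant $\kappa>0$ with the following property. For every $\eps$-factor $L$ and every cube $Q$ as above, there is a set $K\subset Q$ with $|K|\ge\kappa s(t)$ such that $L_{uv}\ne0$ for all $u\succeq v$ in $K$.
\end{proposition}

Applying this to disjoint cubes at every scale gives the lower bounds in Proposition~\ref{prop:main}.

\section{Application to Gaussian fields\label{sec:gauss}}

The distribution $\pi=\mathcal N(0,A^{-1})$ is the lattice Gaussian free field with conductances $c_{xy}$. A Bayesian network on $V$ is a density $q(y)=\prod_vq_v(y_v\mid y_{\mathrm{pa}(v)})$, where the parent sets $\mathrm{pa}(v)$ form a directed acyclic graph. This includes the approximations of \citet{Vecchia1988} with any ordering and any conditioning sets. We place no restriction on the form of the conditionals $q_v$.

\begin{corollary}\label{cor:gauss}
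Let $\eps\le n^{-3C_0}$. Among Bayesian networks with $\KL(\pi\|q)\le\eps$, the minimum of $\sum_v(1+|\mathrm{pa}(v)|)$ is of order $\Phi_1$, and the minimum of $\max_v(1+|\mathrm{pa}(v)|)$ is of order $s(n)$.
\end{corollary}

In three dimensions and at polynomially small error, an average of order $\log^2N$ parents is therefore necessary and sufficient. However, some vertex must have at least of order $N^{1/3}\log^2N$ parents. An accurate approximation cannot use a polylogarithmic conditioning-set size for all vertices, and nonlinear conditionals do not help.

\section{Conclusions\label{sec:concl}}

We have determined the cost of high-accuracy sparse Cholesky factorization on grids of dimension at least three. The answer has the same form as for exact elimination, with the separator size $t^{d-1}$ replaced by $t^{d-2}\min\{t,\log^2(1/\eps)\}$. A drop tolerance and a fixed ordering achieve the optimum, with no regularity of the coefficients beyond uniform ellipticity.

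The results are asymptotic and assume exact arithmetic. We have not optimized the constants or tested the ordering numerically. The lower bound on work concerns the count $F_2$, and does not apply to algorithms that use fast matrix multiplication or compressed blocks. The lower bounds also need a small error, since at constant relative error linear fill is possible \citep{KLPSS2016}. We leave open the transition between that regime and \eqref{eq:regime}, as well as extensions to graded meshes and to matrices with positive off-diagonal entries.

\appendix
\section{Proofs\label{app:proofs}}

\begin{proof}[Proof of Lemma~\ref{lem:ic}]
We claim that when $v$ is about to be processed, $\widetilde S\ge S^{D(v)}$ entrywise on the remaining vertices, and $\widetilde S$ has nonpositive off-diagonal entries there. This holds initially, and dropping entries preserves it. Write $S=S^{D(v)}$. Then $\widetilde S_{vv}\ge S_{vv}>0$, and for $x,y\succ v$,
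\[
0\le\widetilde S_{xv}\widetilde S_{vy}/\widetilde S_{vv}\le S_{xv}S_{vy}/S_{vv}.
\]
By \eqref{eq:step}, the update also preserves the claim. In particular, a retained entry satisfies $\eps/N<|\widetilde S_{uv}|\le|S_{uv}|$.

Each position $(u,v)$ is dropped at most once, and $A-LL^\top$ is the symmetric matrix of dropped values. Its entries are at most $\eps/N$ in absolute value, so its norm is at most $\eps$. Step $v$ makes at most $\nu_v^2$ updates. Every entry that is examined is either a nonzero of $A$ or was created by an update, which gives the operation count.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Let $B=LL^\top$ and $\eta=n^2\eps<1$. By \eqref{eq:spec}, $(1-\eta)A\preceq B\preceq(1+\eta)A$. Hence $B$ is positive definite, and $L$ has a nonzero diagonal. The quadratic form of a Schur complement is obtained by minimizing over the eliminated coordinates. So the same inequalities hold between $S^{D(v)}$ and the corresponding Schur complement $S_B$ of $B$, and $\|S_B-S^{D(v)}\|\le4d\Lambda\eta$. Since $|S^{D(v)}_{uv}|\ge|S^D_{uv}|>4d\Lambda\eta$, we have $L_{uv}L_{vv}=(S_B)_{uv}\ne0$.
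\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:screen}]
For a cube $T$ of side $\tau$, write $f_T$ for the mean of $f$ on $T$ and $\mathcal E_T=\sum_{e\subset T}(\nabla_ef)^2$. The discrete Poincar\'e inequality states that $\sum_{x\in T}(f(x)-f_T)^2\le C\tau^2\mathcal E_T$.

Let $f$ be supported in $D$. Tile $\Z^d$ by cubes of side $\sigma$. Each tile $T$ contains a point $z\in(\sigma\Z)^d$, and $f(z)=0$. Let $\{z\}=T_0\subset T_1\subset\dots\subset T_J=T$ be nested cubes of sides $2^j$. The Poincar\'e inequality on $T_j$ gives
\[
|f_{T_j}-f_{T_{j-1}}|^2\le C2^{j(2-d)}\mathcal E_T .
\]
As $d\ge3$, summing the square roots gives $f_T^2\le C\mathcal E_T$. Therefore $\sum_{x\in T}f(x)^2\le C\sigma^d\mathcal E_T$. Summing over the tiles, we obtain $c\sigma^{-d}I\preceq A_{DD}\preceq4d\Lambda I$.

We now argue as in \citet{Demko1984}. For $0<\alpha<\beta$ and $k\ge1$, Chebyshev approximation gives a polynomial $q$ of degree less than $k$ with $|1-\lambda q(\lambda)|\le2\exp(-k\sqrt{\alpha/\beta})$ on $[\alpha,\beta]$. The $(x,y)$ entry of $q(A_{DD})$ vanishes if $|x-y|\ge k$. Since $\|A_{DD}^{-1}\|\le n^2$,
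\[
|(A_{DD}^{-1})_{xy}|\le2n^2\exp\big(-c|x-y|\sigma^{-d/2}\big).
\]
For $|u-v|\ge2$, the entry $S^D_{uv}$ is a combination, with bounded coefficients, of at most $4d^2$ such entries with $x\sim u$ and $y\sim v$. Thus $|S^D_{uv}|\le Cn^2\exp(-c|u-v|\sigma^{-d/2})$. The lemma follows because $\log(Cn^2N/\eps)\le C\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By Lemma~\ref{lem:ic}, $\nu_v-1$ is at most the number of $u\succ v$ with $|S^{D(v)}_{uv}|>\eps/N$. We use $|W_t|\le dN/t$ and $|P_\sigma|\le N/\sigma^d$. Also, a ball of radius $r$ contains at most $Cr^d/t$ points of $W_t$ if $r\ge t$, and at most $C(1+r/\sigma)^d$ points of $P_\sigma$.

\emph{Small scales.} Let $t<b$ be dyadic and $v\in(W_t\cup P_a)\setminus(W_{2t}\cup P_a)$. There are at most $dN/t$ such vertices. If $S^{D(v)}_{uv}\ne0$, then a lattice path joins $v$ to $u$ with its interior in $D(v)$, because $A_{DD}^{-1}$ is block diagonal over the components of $D$. Neither $v$ nor $D(v)$ meets $W_{2t}$, so $|u-v|\le2t$. Every $u\succ v$ lies in $W_t\cup P_a$. Using $t<b=a^d$ and $b\le\ell^2$, we get
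\[
\nu_v\le Ct^{d-1}+C(1+t/a)^d\le Ct^{d-1}=Cs(t).
\]
These vertices contribute at most $CNt^{-1}s(t)^p=CNt^{-d}s(t)^{p+1}$ to $F_p$.

\emph{Large scales.} Put $R_a=W_b\cup P_a$, and $R_\sigma=P_\sigma$ for dyadic $\sigma>a$. The remaining vertices lie in the sets $R_\sigma\setminus P_{2\sigma}$ with $a\le\sigma\le n$, and $|R_\sigma|\le CN/\sigma^d$. Let $v$ be in such a set, and put $r_\sigma=\sigma^{d/2}\ell$. Then $D(v)$ avoids $P_{2\sigma}$, and every $u\succ v$ lies in $R_\sigma$. Note that $r_\sigma\ge\sigma$ and $r_a=\sqrt b\,\ell\ge b$. Lemma~\ref{lem:screen} gives
\begin{equation}\label{eq:col}
\nu_v\le C\min\{r_\sigma,n\}^d/\sigma^d .
\end{equation}

Suppose first that $r=r_\sigma\le n$. Then $\sigma^d\ge2^{-d}m\ge2^{-d}\min\{r,\ell^2\}$, so $r^2\ge c\ell^2\min\{r,\ell^2\}$, and hence $r\ge c\ell^2$. Since $\sigma^{-d}=\ell^2/r^2$, we find
\[
\nu_v\le Cr^{d-2}\ell^2\le Cs(r),\qquad |R_\sigma|\le CNr^{-d}s(r).
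\]
The contribution to $F_p$ is at most $CNr^{-d}s(r)^{p+1}$. Successive values of $r_\sigma$ differ by the factor $2^{d/2}>2$, so these contributions sum to at most $C\Phi_p$.

If $r_\sigma>n$, then $\sigma^d\ge\max\{n^2/\ell^2,2^{-d}m\}$, and so $N/\sigma^d\le Cs(n)$. The contributions $C(N/\sigma^d)^{p+1}$ form a geometric series with sum at most $Cs(n)^{p+1}\le C\Phi_p$. In all three cases we have also shown that $\nu_v\le Cs(n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plain}]
The argument for \eqref{eq:col} applies with $a=b=1$. It gives $\nu_v\le C\sigma^{3/2}\ell^3$ for each of the at most $N/\sigma^3$ vertices of $P_\sigma\setminus P_{2\sigma}$. Now sum over dyadic $\sigma\le n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:visible}]
Let $D'=D\setminus\{x\}$. Since $Ah_x=0$ on $D'$, the restriction of $h_x$ to $D'$ equals $-A_{D'D'}^{-1}A_{D'x}$. For $u\in K(x,\delta)$, it follows that
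\[
S^{D'}_{ux}=(Ah_x)(u)=-\sum_{y\sim u}c_{uy}h_x(y)\le-\delta ,
\]
and likewise for $v$. Apply \eqref{eq:step} with pivot $x$, using $S^{D'}_{uv}\le0$ and $S^{D'}_{xx}\le2d\Lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prop}]
Let $f=h_x+\delta$ and $\psi=\log f$.

\emph{Step 1: an energy bound.} Let $T\ni x$ be a dyadic subcube of side $\tau$. We show that
\begin{equation}\label{eq:energy}
\sum_{e\subset T\setminus K}(\nabla_e\psi)^2\le C(\tau^{d-2}+M\tau^d).
\end{equation}
Put $\chi(y)=(1-\operatorname{dist}(y,T)/\tau)_+$. The support of $\chi$ and all its neighbors lie in $3T\subset Q$. For $y\notin K$ in this support, define
\[
A'f(y)=\sum_{z\sim y,\ z\notin K}c_{yz}\big(f(y)-f(z)\big),
\]
and let $k(y)$ be the number of neighbors of $y$ in $K$. Since $f>0$,
\[
A'f(y)\ge(Ah_x)(y)-\Lambda k(y)f(y).
\]
If $y\in D$, then $(Ah_x)(y)\ge0$, because $h_x$ is harmonic on $D\setminus\{x\}$ and maximal at $x$. If $y\notin D$, then $y\notin K$ implies that $h_x<\delta/N$ at all neighbors of $y$. In that case $(Ah_x)(y)\ge-2d\Lambda f(y)/N$. In both cases,
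\[
A'f(y)\ge-\Lambda\big(k(y)+2d/N\big)f(y).
\]
Multiply by $\chi(y)^2/f(y)$ and sum over $y\notin K$. Summation by parts over the edges $e=\{y,z\}\subset Q\setminus K$ gives
\begin{equation}\label{eq:test}
\sum_ec_e\Big(\chi(y)^2+\chi(z)^2-\chi(y)^2\frac{f(z)}{f(y)}-\chi(z)^2\frac{f(y)}{f(z)}\Big)\ge-2d\Lambda\big(|K\cap3T|+1\big).
\end{equation}
By the arithmetic--geometric mean inequality, each bracket is at most $(\nabla_e\chi)^2$. For $e\subset T$, the bracket equals $2-2\cosh(\nabla_e\psi)\le-(\nabla_e\psi)^2$. Since $\sum_e(\nabla_e\chi)^2\le C\tau^{d-2}$ and $|K\cap3T|\le M\tau^d$, inequality \eqref{eq:test} implies \eqref{eq:energy}.

\emph{Step 2: a random path.} Let $\{x\}=T_0\subset T_1\subset\dots\subset T_J=Q_0$ be the dyadic subcubes containing $x$, with sides $\tau_j=2^j$. Choose independent uniform points $y_j\in T_j$. Join $y_{j-1}$ to $y_j$ by the path $\gamma_j\subset T_j$ that adjusts the first coordinate, then the second, and so on. This path has at most $d\tau_j$ edges.

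For a given vertex to lie on the $i$th leg of $\gamma_j$, it must share its first $i-1$ coordinates with $y_j$ and its last $d-i$ coordinates with $y_{j-1}$. Hence any given vertex or edge lies on $\gamma_j$ with probability at most $C\tau_j^{1-d}$. The probability that some $\gamma_j$ meets $K$ is therefore at most
\[
\sum_{j=1}^JC\tau_j^{1-d}M\tau_j^d\le CMt\le1/8 ,
\]
provided that $c_1$ is small enough. Moreover, by Cauchy--Schwarz and \eqref{eq:energy},
\[
\mathbb E\sum_{e\subset\gamma_j\setminus K}|\nabla_e\psi|\le C\Big(\tau_j\cdot\tau_j^{1-d}\big(\tau_j^{d-2}+M\tau_j^d\big)\Big)^{1/2}\le C(1+\tau_j\sqrt M).
\]
The sum of these bounds over $j$ is at most $C(\log t+t\sqrt M)$. By Markov's inequality, with probability at least $3/4$ all the paths avoid $K$ and
\[
|\psi(y_J)-\psi(x)|\le C_1(\log t+t\sqrt M).
\]
Finally, $\psi(x)\ge0$ and $y_J$ is uniform on $Q_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
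\emph{Step 1: constants.} We use the Hardy--Littlewood weak-type maximal inequality on $\Z^d$. For a finite set $K$ and $M>0$, it implies that at most $C_2|K|/M$ points of $Q_0$ lie in a dyadic subcube $T$ with $|K\cap3T|>M|T|$. Indeed, $3T$ is contained in a ball of volume at most $5^d|T|$ centered at any given point of $T$. Set
\[
\theta=\frac1{4d+2},\qquad \delta=\eps^{1/16},\qquad M=\frac{C_2\kappa}{\theta}\,\frac{s(t)}{t^d}.
\]
Then $Mt\le C_2\kappa/\theta$ and $t\sqrt M\le(C_2\kappa/\theta)^{1/2}\ell$. Choose $\kappa$ so small that $Mt\le c_1$ and $C_1t\sqrt M\le\ell/64$. For $C_0$ large, \eqref{eq:regime} gives $C_1\log t\le\ell/64$ and $e^{-\ell/32}\ge2\delta$.

Call $D\subset Q$ \emph{transparent} if there is $x\in D$ with $h_x^D\ge\delta$ on at least three quarters of $Q_0$. With our choice of constants, $D$ is transparent whenever the hypotheses of Lemma~\ref{lem:prop} hold for some $x$ and $K$.

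\emph{Step 2: a critical time.} As elimination proceeds, the set of eliminated vertices in $Q$ grows from $\emptyset$ to $Q$, one vertex at a time. The empty set is not transparent. The set $Q$ is transparent, by Lemma~\ref{lem:prop} with $K=\emptyset$. So at some step the set $D$ is not transparent, while the next set $D^+=D\cup\{z\}$ is. Let $x\in D^+$ witness this.

Let $X$ consist of those points of $D$ that equal $x$ or are neighbors of $z$. A walk from $y\ne z$ that reaches $x$ within $D^+$ either does so within $D$, or visits a neighbor of $z$ just before its first visit to $z$. Hence
\[
h_x^{D^+}(y)\le\sum_{x'\in X}h_{x'}^D(y),\qquad y\ne z .
\]
Since $|X|\le2d+1$ and $t^d\ge8$, there are $x_1\in X$ and $B\subset Q_0$ such that
\[
|B|\ge\frac{3t^d/4-1}{2d+1}\ge\theta t^d,\qquad h_{x_1}^D\ge\delta_1:=\frac{\delta}{2d+1}\ \text{ on }B .
\]
From now on, hitting probabilities and visible sets refer to $D$. Define $K=K(x_1,\delta_1\delta/N)$.

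\emph{Step 3: the set $K$ is large.} Suppose that $|K|<\kappa s(t)$. Then $C_2|K|/M<\theta t^d$. So there is $x_2\in B$ such that $|K\cap3T|\le M|T|$ for every dyadic subcube $T\ni x_2$. We have $x_2\in D$, since $h_{x_1}(x_2)>0$. By the strong Markov property,
\[
h_{x_1}(y)\ge h_{x_2}(y)\,h_{x_1}(x_2)\ge\delta_1h_{x_2}(y),
\]
so $K(x_2,\delta/N)\subset K$. Lemma~\ref{lem:prop} now applies at $x_2$ and shows that $D$ is transparent. This is a contradiction, and so $|K|\ge\kappa s(t)$.

\emph{Step 4: the block is dense.} By Lemma~\ref{lem:visible}, distinct $u,v\in K$ satisfy
\[
|S^D_{uv}|\ge c\,\eps^{1/4}/N^2>4d\Lambda n^2\eps ,
\]
where the last inequality holds for $C_0$ large. Every vertex of $K\subset Q\setminus D$ comes after all of $D$ in the ordering. Lemma~\ref{lem:rigid} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The upper bounds and the operation count follow from Proposition~\ref{prop:upper} and Lemma~\ref{lem:ic}.

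Let $L$ be any $\eps$-factor, and let $t$ be dyadic with $2\le t\le n/3$. The grid contains at least $(n/6t)^d$ disjoint cubes of side $3t$. Each contains a set $K$ as in Proposition~\ref{prop:block}, and at least half of the columns indexed by $K$ have at least $|K|/2$ nonzeros. Hence
\[
\big|\{v:\nu_v\ge\kappa s(t)/2\}\big|\ge cNt^{-d}s(t).
\]
The largest admissible $t$ gives $\max_v\nu_v\ge cs(n)$. Since $s(2t)\ge2s(t)$, each $v$ satisfies
\[
\sum_{t\text{ dyadic}}s(t)^p\,\mathbf 1\{\nu_v\ge\kappa s(t)/2\}\le C\nu_v^{\,p}.
\]
Summing over $v$ yields
\[
F_p(L)\ge cN\sum_{2\le t\le n/3,\ t\text{ dyadic}}t^{-d}s(t)^{p+1}.
\]
This sum is nonempty and omits at most three terms of $\Phi_p$. Consecutive terms are comparable, so $F_p(L)\ge c\Phi_p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
For a nonsingular triangular $L$, the distribution $q_L=\mathcal N(0,(LL^\top)^{-1})$ is a Bayesian network with $\mathrm{pa}(v)=\{u\succ v:L_{uv}\ne0\}$. If $\mu_1,\dots,\mu_N$ are the eigenvalues of $A^{-1}LL^\top$, then
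\[
\KL(\pi\|q_L)=\tfrac12\sum_i(\mu_i-1-\log\mu_i).
\]
For an $\eps$-factor, $|\mu_i-1|\le n^2\eps$, and so $\KL(\pi\|q_L)\le Nn^4\eps^2\le\eps$. This gives the upper bounds.

Conversely, let $q$ be any Bayesian network with $\KL(\pi\|q)\le\eps$. Order $V$ so that parents come after their children. Replacing each $q_v$ by the true conditional $\pi(y_v\mid y_{\mathrm{pa}(v)})$ does not increase the divergence. These conditionals are linear and Gaussian, so the result is $q_L$ for a triangular $L$ with $\nu_v\le1+|\mathrm{pa}(v)|$. Then $|\mu_i-1|\le3\sqrt\eps$ for all $i$, and
\[
\|A-LL^\top\|\le12d\Lambda\sqrt\eps\le\eps^{1/3}.
\]
Apply Proposition~\ref{prop:main} with error $\eps^{1/3}$. Replacing $\ell$ by $\ell/3$ changes $\Phi_1$ and $s(n)$ only by constant factors.
\end{proof}

\end{document}
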